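\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\def\mF{\mathbb F} \def\mZ{\mathbb Z} \def\mQ{\mathbb Q}
\def\kO{\mathcal O} \def\kB{\mathcal B} \def\kP{\mathcal P}
\def\kX{\mathcal X} \def\kY{\mathcal Y} \def\kS{\mathcal S} \def\kQ{\mathcal Q}
\def\Th{\Theta} \def\Om{\Omega} \def\om{\omega} \def\si{\sigma}
\def\la{\lambda} \def\eps{\varepsilon}
\def\sat{\operatorname{Sat}} \def\Pic{\operatorname{Pic}}
\def\End{\operatorname{End}} \def\Gal{\operatorname{Gal}}
\def\Stab{\operatorname{Stab}} \def\Alb{\operatorname{Alb}}
\def\gen#1{\langle#1\rangle}

\title[Solvable quotients of fundamental groups]
{Solvable quotients of fundamental groups\\ of curves in positive characteristic}
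\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that only finitely many smooth projective curves of genus at least $2$ over
$\overline{\mF}_p$ have a given maximal $3$-step solvable quotient of the fundamental
group. The maximal metabelian quotient already leaves only finitely many isogeny classes
for the Jacobian and, if $p\le3$, only finitely many curves. This answers a question of
Tong in characteristics $2$ and $3$. We also prove that, in every positive
characteristic, the metabelian quotient varies in every non-isotrivial family.
\end{abstract}

\maketitle

In positive characteristic the geometric fundamental group of a projective curve depends
on the moduli of the curve. Pop and Sa\"idi \cite{ps} and Raynaud \cite{r2} proved, for
several classes of curves over $\overline{\mF}_p$, that it determines the curve up to
finitely many possibilities. Tamagawa \cite{ta} proved this for all curves of genus
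$g\ge2$. Sa\"idi and Tamagawa \cite{st} deduced that the group varies in every
non-isotrivial family over any field of characteristic $p$. These works use Raynaud's
theta divisor $\Th$ \cite{r1}, whose torsion points govern the $p$-ranks of cyclic covers.

This paper asks how much of the group is needed. The abelianization is too small, since
it depends only on the genus and the $p$-rank. The general proofs in \cite{ta,st} apply
$\Th$ at the top of a tower of three cyclic covers \cite[Remark 2.5]{st}, so they involve
the $5$-step solvable quotient. Tong \cite[Introduction]{to} asked whether the cyclic
covers of the curve itself suffice. Namely, if the same cyclic covers are new-ordinary on
the generic and the special fibre of a curve over $\overline{\mF}_p[[t]]$, must the curve
be constant? This is a question about the metabelian quotient. He answered it for a
supersingular special fibre and named two obstacles in general: possible abelian components
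of $\Th$, and the \emph{saturation of torsion}. The latter means that a cover detects only
whether some generator of a cyclic subgroup lies on $\Th$.

We dispose of the first obstacle in Section \ref{s2}. Our main tool is a theorem on the
second one (Section \ref{s3}). It produces torsion points on a divisor all of whose
generating multiples avoid a given subvariety. In Section \ref{s4} we deduce that, under
Tong's hypothesis, the Jacobian is always isogenous to a constant one, and that the curve
is constant if $p\le3$, if the $p$-rank is at least $g-1$, or if $\Th$ is irreducible. The
remaining case of his question, in which $p\ge5$ and $\Th$ is reducible, is not settled
here. Two further results hold without any restriction. Tamagawa's theorem is true for the
$3$-step solvable quotient (Section \ref{s5}). The theorem of Sa\"idi and Tamagawa is true
for the metabelian quotient (Section \ref{s6}), and this derived length is the least
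possible.

\section{Cyclic covers, theta divisors\\ and specialization}
\label{s1}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$\mF=\overline{\mF}_p$. Unless it serves as the base of a family, a \emph{curve} is smooth,
projective, geometrically connected and of genus $g\ge2$. An object over an algebraically
closed field is \emph{constant} if it can be defined over $\mF$. We write $\Pi_i(X)$ for
the maximal $i$-step solvable quotient of $\pi_1(X)$.

Let $A$ be an abelian variety. We denote by $A\{p'\}$ the group of its torsion points of
order prime to $p$. For a torsion point $x$, the \emph{saturation} $\sat(x)$ is the set of
generators of the group $\gen x$. A subvariety of $A$ is \emph{abelian} if it is a
translate of an abelian subvariety. It \emph{generates} $A$ if it lies in no translate of
a proper abelian subvariety. We use freely that abelian subvarieties and homomorphisms do
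not change under extension of an algebraically closed ground field.

Let $F:X\to X_1$ be the relative Frobenius of a curve $X$, let $J$ and $J_1$ be the
Jacobians of $X$ and $X_1$, and let $\theta$ be the principal polarization of $J_1$. The
sheaf $\kB$ of locally exact differentials is the kernel of the Cartier operator
$F_*\Om_X\to\Om_{X_1}$. By a \emph{cyclic cover} we mean a connected \'etale cyclic cover
$Y\to X$ of degree prime to $p$. Such covers correspond to the subgroups $\gen x$ with
$x\in J_1\{p'\}$. The \emph{new part} of the Jacobian of $Y$ is its quotient by the images
of the Jacobians of all the other intermediate covers. The cover is \emph{new-ordinary} if
the new part is ordinary. We use the following facts, due to Raynaud \cite{r1}; see also
\cite[\S\,1]{st} and \cite[\S\,1]{to}.
\begin{itemize}
\item The set of $L\in J_1$ with $H^0(\kB\otimes L)\ne0$ is the support of a canonical
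effective divisor $\Th$, algebraically equivalent to $(p-1)\theta$. In a family of curves,
$\Th$ is a relative Cartier divisor.
\item The cover attached to $x\in J_1\{p'\}$ is new-ordinary if and only if
$\sat(x)\cap\Th=\emptyset$.
\end{itemize}

Let $\kX$ be a curve over $k[[t]]$, and let $K$ be an algebraic closure of $k((t))$. We
mark the geometric generic and the special fibres by the indices $K$ and $s$. There is a
surjective specialization homomorphism $\pi_1(X_K)\to\pi_1(X_s)$ of finitely generated
profinite groups \cite{sga}. Specialization identifies the cyclic covers of the two
fibres, and also the groups $J_{1,K}\{p'\}$ and $J_{1,s}\{p'\}$.

\begin{defin}\label{11}
The curve $\kX$ is \emph{new-constant} if every cyclic cover that is new-ordinary over
$X_K$ is new-ordinary over $X_s$. Equivalently, for $x\in J_1\{p'\}$, if $\sat(x)$ meets
$\Th_s$, then it meets $\Th_K$.
\end{defin}

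\begin{prop}\label{12}
If specialization is bijective on $\Pi_2$, then $\kX$ is new-constant. If it is bijective
on $\Pi_3$, then every cyclic cover of $\kX$ is new-constant.
\end{prop}
\begin{proof}
Write $G^{[i]}$ for the closed derived series of $G=\pi_1(X_K)$. A cyclic cover $Y$
corresponds to an open subgroup $H\supseteq G^{[1]}$, so $H^{[i]}\supseteq G^{[i+1]}$.
Hence bijectivity on $\Pi_{i+1}(X)$ implies bijectivity on $\Pi_i(Y)$. For $i=1$ this says
that the $p$-ranks of all cyclic covers are preserved. The Jacobian of $Y$ is isogenous to
the product of the new parts of the intermediate covers, so the $p$-ranks of the new parts
are preserved as well. This proves the first claim, and the case $i=2$ gives the second.
\end{proof}

The passage from specialization to finiteness is standard \cite{ps,ta}.

\begin{lemma}\label{13}
\begin{enumerate}
\item Consider a family of curves over an irreducible $k$-variety $V$. Suppose that the
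groups $\Pi_i(X_s)$ are isomorphic for all $s$ in a dense set $\Sigma\subseteq V(k)$. Then
specialization from any generization of a point $s\in\Sigma$ to $s$ is bijective on
$\Pi_i$.
\item Let $\Sigma$ be an infinite set of non-isomorphic curves over $\mF$ with isomorphic
groups $\Pi_i$, where $i\ge1$. Then two different members of $\Sigma$ are fibres of a
family over a smooth connected curve, and specialization to these fibres is bijective on
$\Pi_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A finite quotient of the geometric generic group $\Pi_i$ occurs for all fibres over a
dense open set, hence for all $s\in\Sigma$. So the two groups have the same finite
quotients. A surjection between finitely generated profinite groups with the same finite
quotients is bijective. The group of any other generization lies between these two.

(2) The group determines the genus. In a fine moduli space of curves with level structure,
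let $V$ be a component of positive dimension of the closure of the preimage of $\Sigma$.
Apply (1), and normalize an irreducible curve in $V$ through points lying over two
different members of $\Sigma$.
\end{proof}

\section{Abelian subvarieties}
\label{s2}

Tong \cite{to} showed that $\Th$ has no abelian component if $p=3$, or if $X$ is ordinary
of genus $2$. We need this for all curves, so we include a proof. Like Raynaud's proof
that $\Th$ exists, it uses the kernel of the Verschiebung $V=F^*:J_1\to J$.

\begin{prop}\label{21}
Let $P\subset J_1$ be an abelian subvariety of dimension $m$, where $1\le m\le g-1$. Every
translate of $P$ contains a point $L$ with $h^0(\kB\otimes L)\le g-1-m$. In particular, no
component of $\Th$ is abelian.
\end{prop}
\begin{proof}
For $L\notin\ker V$ the Cartier operator gives a linear map
\[
 C_L:H^0(X,\Om_X\otimes F^*L)\to H^0(X_1,\Om_{X_1}\otimes L)
\]
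between spaces of dimension $g-1$, with kernel $H^0(\kB\otimes L)$. These maps form a
morphism $C$ of vector bundles on $J_1\setminus\ker V$. Suppose that $\bigwedge^mC$
vanishes at all points of a translate of $P$ outside $\ker V$. Fix such a point $L$.

Let $Q$ be the quotient of $\Alb X$ whose Frobenius twist $Q_1$ is dual to $P$, and let
$a:X\to Q$ be the natural map. Since $a^*$ is injective on $1$-forms, the sum map
$s:X^m\to Q$ is generically \'etale. Let $H\subset P$ be the kernel of
$F^*:\Pic^0Q_1\to\Pic^0Q$. It is the Cartier dual of $G=\ker(F:Q\to Q_1)$. The translate of
$P$ is reduced and $H\subset\ker V$, so $\bigwedge^mC$ vanishes on the subscheme $L+H$.

Let $\kP$ be the Poincar\'e bundle on $Q_1\times H$. Then $F^*\kP$ has a nowhere vanishing
section $t$. Write $t=\eps\cdot F^*e$, where $e$ trivializes $\kP$ at the generic point of
$Q_1$, and expand the unit $\eps\in k(Q)\otimes\kO(H)$ as $\sum f_i\otimes\la_i$ in a basis
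$(\la_i)$ of $\kO(H)$. We claim that $(f_i)$ is a basis of $k(Q)$ over $k(Q_1)$. Indeed,
$G$ acts on $\eps$ through the Cartier pairing $\chi\in\kO(G)\otimes\kO(H)$, up to
inversion \cite[\S\,15]{mu}. Under the isomorphism
$k(Q)\otimes_{k(Q_1)}k(Q)\simeq k(Q)\otimes\kO(G)$ the element $1\otimes\eps$ therefore
becomes $\eps\chi^{\pm1}$. The coefficients of $\chi^{\pm1}$ form a basis of $\kO(G)$ and
$\eps$ is a unit, whence the claim. As $s$ is generically \'etale, the functions $s^*f_i$
form a basis of $k(X^m)$ over $k(X_1^m)$.

Choose linearly independent $\om_1,\dots,\om_m\in H^0(\Om_X\otimes F^*L)$. Their
determinant $\om=\det(\om_i(x_j))$ is a nonzero twisted $m$-form on $X^m$. The Cartier
operator of $X^m$ is the exterior product of those of the factors, and $s_1^*\kP$ is the
exterior product of the bundles $a_1^*\kP$. Hence the Cartier operator sends
$\om\otimes s^*t$, up to a unit of $\kO(H)$, to the determinant of the sections
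$C(\om_i\otimes a^*t)$. This is zero, because $\bigwedge^mC=0$ on $L+H$. Trivializing $L$
at the generic point, we find that the Cartier operator kills all the forms
$s^*f_i\cdot\om$. Then it kills every rational $m$-form on $X^m$, which is absurd.
\end{proof}

\section{Saturation of torsion}
\label{s3}

In this section all varieties are over $\mF$ or over a finite field $\mF_q$, so all points
of abelian varieties are torsion. We write $\si$ for the $q$-th power Frobenius, and
$\mF_q^{(n)}$ for the union of the fields $\mF_{q^r}$ with $r$ prime to $n$.

We control all multiples of a point at once by making some of its translates Galois
conjugate to it. Such conjugates were used by Boxall \cite{bo}.

\begin{lemma}\label{31}
Let $Z$ be a proper closed subset of an abelian variety $A\ne0$.
\begin{enumerate}
\item There is a finite union $U$ of proper closed subgroups such that, for $e\notin U$,
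the set $Z$ contains no translate of $\gen e$.
\item Let $A$ and $Z$ be defined over $\mF_q$, and let $e\notin U$. If the Galois orbit of
a point $c$ contains $c+\gen e$, then $\sat(c)\cap Z=\emptyset$.
\item There is a point $y\ne0$, whose order is a power of a prime different from $p$, with
$\sat(y)\cap Z=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $E_j$ be the set of $e$ such that $c,c+e,\dots,c+je\in Z$ for some $c$. These
closed sets decrease, so they stabilize at some $E$. Let $e$ be a geometric generic point
of a component of $E$. A translate of the closure $\Gamma$ of $\gen e$ lies in $Z$, so the
identity component $\Gamma^0$ is a proper abelian subvariety. It is defined over $\mF$.
Hence the component lies in $[i]^{-1}\Gamma^0$ for some $i>0$.

(2) The order of $e$ divides that of $c$. If $u$ is prime to the order of $c$ and $uc\in Z$,
then $Z$ contains $u(c+\gen e)=uc+\gen e$.

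(3) For a large prime $m$, the set $U\cap A[m]$ is a union of fewer than $m$ proper
subspaces, so there is $e\in A[m]\setminus U$. Take $q$ such that $A$, $Z$ and $e$ are
defined over $\mF_q$. Let $y$ be the $m$-primary component of a solution of $\si y-y=e$,
and apply (2).
\end{proof}

We shall twice use the following remark about an abelian variety $A$ over $\mF_q$ and a
prime $\ell$:
\begin{equation}\label{e31}
 A(\mF_{q^r})[\ell^\infty]=A(\mF_q)[\ell^\infty]\quad\text{for all large primes } r.
\end{equation}
Indeed, if $r\ne\ell$ and $r$ is prime to the order of $\si$ on $A(\mF)[\ell]$, then
$1+\si+\dots+\si^{r-1}$ is injective on this group, hence on $A(\mF)[\ell^\infty]$.

The next lemma is a theorem of Anderson and Indik \cite{ai}, with control of the field of
definition.

\begin{lemma}\label{32}
Let $Y$ be a smooth geometrically irreducible variety over $\mF_q$, and $\phi:Y\to A$ a
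morphism to an abelian variety over $\mF_q$. Suppose that the smallest abelian subvariety
$b+B$ containing $\phi(Y)$, in the sense of Section \ref{s1}, has a point $b\in A\{p'\}$.
If $p\nmid n$, there is $y\in Y(\mF_q^{(n)})$ with $\phi(y)\in A\{p'\}$.
\end{lemma}
\begin{proof}
Denote $p$-primary components by the index $p$. We may enlarge $\mF_q$ inside
$\mF_q^{(n)}$, so assume that $Y$ has a rational point $y_0$. Let $\alpha:Y\to\Alb Y$ be
the Albanese map with $\alpha(y_0)=0$. Then $\phi=h\alpha+\phi(y_0)$, where $h$ is a
homomorphism onto $B$, and $\phi(y_0)_p\in B$. The group $\Gal(\mF/\mF_q^{(n)})$ has order
prime to $p$. So there is a point $v\in(\Alb Y)(\mF_q^{(n)})$ of $p$-power order with
$h(v)=-\phi(y_0)_p$. We may assume that $v$ is rational.

By the universal property of $\alpha$, the pullback to $Y$ of the Lang cover $\si-1$ of
$\Alb Y$ is geometrically connected. By the Chebotarev theorem, for every large $r$ there
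is $y\in Y(\mF_{q^r})$ with $\sum_{i<r}\si^i\alpha(y)=rv$. Take for $r$ a large prime. By
\eqref{e31} the point $\alpha(y)_p$ is rational, so $r\alpha(y)_p=rv$. Thus
$\alpha(y)_p=v$ and $\phi(y)_p=0$.
\end{proof}

We now lift the points of Lemma \ref{31}(2) along a dominant map. The use of disjoint
translates of the branch locus resembles Hilbert irreducibility for algebraic groups
\cite{za}.

\begin{lemma}\label{33}
Let $\rho:A\to\bar A\ne0$ be the quotient of an abelian variety by an abelian subvariety.
Let $W\subseteq A$ be a geometrically irreducible closed subvariety that generates $A$ and
maps onto $\bar A$, and let $\bar Z\subsetneq\bar A$ be closed. Suppose that all these are
defined over $\mF_q$, that $p\nmid n$, and that
\begin{itemize}
\item[($*$)] outside any finite union of proper closed subgroups of $\bar A_\mF$ there are
points of $\bar A(\mF_q^{(n)})$ of arbitrarily large prime order.
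\end{itemize}
Then there is $x\in W(\mF_q^{(n)})$ of order prime to $p$ such that
$\sat(\rho x)\cap\bar Z=\emptyset$.
\end{lemma}
\begin{proof}
Let $L_1$ be the separable algebraic closure of $\mF(\bar A)$ in $\mF(W)$, and let $L_0$ be
its largest subextension unramified at all prime divisors of $\bar A$. By purity and the
Serre--Lang theorem, $L_0=\mF(A')$ for an \'etale isogeny $\nu:A'\to\bar A$. The field
$L_0$ is Galois stable, so the variety $A'$ and the map $\nu$ are defined over $\mF_q$. On
a dense open subset $W^\circ$ we have $\rho=\nu\psi$, with $\psi:W^\circ\to A'$ flat and
defined over $\mF_q$.

Let $R_1,\dots,R_b$ be the prime divisors of $A'$ at which $L_1$ ramifies. Each set
$\{v\mid R_i+v=R_j\}$ is empty or a torsion translate of a proper closed subgroup, so it
lies in a proper closed subgroup. Add the images of these subgroups to the set $U$ that
Lemma \ref{31} attaches to $\bar Z$. By ($*$), choose $e\in\bar A(\mF_q^{(n)})\setminus U$
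of prime order $m\nmid np\deg\nu$. We may assume that $e$ is rational. Translation by $e$
lifts to a unique translation $e'$ of $A'$ of order $m$, which is defined over $\mF_q$. By
the choice of $U$, the $m$ translates of $\bigcup R_i$ by $\gen{e'}$ have pairwise no
common component. Set
\[
 Y=\{\,(u_j)_{j\in\mZ/m}\in(W^\circ)^m\mid\psi(u_{j+1})=\psi(u_j)+e'\,\}.
\]

\emph{The variety $Y$ is geometrically irreducible.} It is flat over $A'$. It suffices to
show that the Galois group of $L_0$ is transitive on $\prod_j\Om_j$, where $\Om_j$ is the
set of embeddings of the $j$-th translate of $L_1$ into a separable closure of $L_0$. Let
$I_j$ be the normal subgroup generated by the inertia groups at the branch divisors of
that translate. It acts trivially on $\Om_i$ for $i\ne j$. It is transitive on $\Om_j$,
since $L_1/L_0$ has no nontrivial unramified subextension. The claim follows.

\emph{The smallest translate of an abelian subvariety of $A^m$ containing $Y$ has a point
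of order prime to $p$.} Let $B$ be this abelian subvariety, and write the projection
$A^m\to A^m/B$ as $\sum_j\la_j(u_j)$. It takes a constant value $\beta$ on $Y$. One
coordinate $u_j$ of a point of $Y$ can be moved freely in its fibre of $\psi$. So $\la_j$
is constant on general fibres of $\psi$. Hence $F^a\la_j=\mu\psi$ on $W^\circ$ for a power
$F^a$ of the Frobenius and a rational map $\mu$, which must be a translate of a
homomorphism. Thus $(\rho,F^a\la_j)(W)$ lies in a translate of an abelian variety of
dimension $\dim\bar A$. Since $W$ generates $A$, the homomorphism $\la_j$ kills $\ker\rho$.
Write $\la_j=\mu_j\rho$. Then $\beta=\sum_j\mu_j(c+je)$ for a dense set of points
$c\in\bar A$. Therefore $\sum_j\mu_j=0$ and $m\beta=0$, which proves the claim.

Let $\tau$ be the cyclic shift of $A^m$. Twist the $\mF_q$-structures of $A^m$ and $Y$ by
$\tau$, so that the $\mF_{q^r}$-points are the solutions of $\si^ry=\tau^ry$. Apply Lemma
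\ref{32}, with $nm$ in place of $n$, to the smooth locus of the twisted $Y_{\rm red}$. We
get a point $(u_j)\in Y$ of order prime to $p$, with $\si^ru_j=u_{j+r}$ for some $r$ prime
to $nm$. The point $x=u_0$ lies in $W(\mF_{q^{rm}})\subseteq W(\mF_q^{(n)})$, and
$\si^r(\rho x)=\rho x+re$. It remains to use Lemma \ref{31}(2).
\end{proof}

\begin{theorem}\label{34}
Let $A$ be an abelian variety over $\mF$, and $N\subseteq A$ a simple abelian subvariety.
Let $D\subset A$ be an irreducible divisor that is neither abelian nor $N$-invariant. Let
$Z\subsetneq A$ be a closed subset all of whose components of codimension $1$ are
$N$-invariant. Then there is $x\in D\cap A\{p'\}$ with $\sat(x)\cap Z=\emptyset$.
\end{theorem}
\begin{proof}
Set $d=\dim N$. Note that $D$ maps onto $A/N$, since it is not $N$-invariant. We consider
three cases.

\smallskip
(a) $d=1$. The image $\bar Z$ of $Z$ is a proper subset of $A/N$, and $D$ generates $A$.
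Apply Lemma \ref{33} with $W=D$ and $n=1$. Condition ($*$) was checked in the proof of
Lemma \ref{31}(3).

\smallskip
(b) $A=N$ and $d\ge2$. Here $D$ is ample and $\dim Z\le d-2$. Take $q$ such that $N$, $D$,
$Z$ and all endomorphisms of $N$ are defined over $\mF_q$. Let $E$ be the centre of
$\End(N)\otimes\mQ$. Since $\prod_\ell(1-1/\ell)=0$ and the factors tend to $1$, there is an
integer $n$, prime to $p$ and to the discriminant of $E$, such that
\begin{equation}\label{e32}
 1-\frac2d<\frac{\varphi(n)}n\le1-\frac1d .
\end{equation}
Let $\zeta$ be a primitive $n$-th root of unity, and consider the projection
\[
 \rho:N^n=N\otimes\mZ[T]/(T^n-1)\longrightarrow\bar A=N\otimes\mZ[\zeta].
\]
Its kernel is the abelian variety $B=N\otimes I$, where the ideal $I$ has rank
$n-\varphi(n)\ge n/d$. Twist both $\mF_q$-structures by the action of $T$. Then $N^n$
becomes the Weil restriction of $N$ from $\mF_{q^n}$. In particular, the coordinates of a
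point of $N^n(\mF_q^{(n)})$ are Galois conjugate to each other. Set $W=D^n$ and
$\bar Z=\rho(Z^n)$. We verify the hypotheses of Lemma \ref{33}.

Clearly $W$ generates $N^n$. By \eqref{e32},
$\dim\bar Z\le n(d-2)<d\varphi(n)=\dim\bar A$.

To see that $\rho(W)=\bar A$, we show that $D^n$ meets every translate of $B$. Choose a set
$S_0\subseteq\mZ/n$ of $n-\varphi(n)$ coordinates that are linearly independent on $I$. All
its shifts have the same property. For any $S\subseteq\mZ/n$, some shift of $S_0$ meets $S$
in at least $|S||S_0|/n\ge|S|/d$ elements. Hence the projection of $B$ to $N^S$ has
dimension at least $|S|$. Now we use the following form of \cite[Theorem A]{cc}. Let
$D_1,\dots,D_n$ be pullbacks of ample classes under morphisms $V\to V_i$ of irreducible
projective varieties. If the image of $V$ in $\prod_{i\in S}V_i$ has dimension at least
$|S|$ for every $S$, then $D_1\cdots D_n\cdot H^{\dim V-n}>0$ for an ample class $H$. Taking
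for $V$ a translate of $B$, we get the claim.

It remains to check ($*$). The orders of the groups $\bar A(\mF_{q^r})$, for primes $r$,
are unbounded. By \eqref{e31}, the space $V_m=\bar A(\mF_q^{(n)})[m]$ is therefore nonzero
for infinitely many primes $m$. It is stable under $R=\End(N)\otimes\mZ[\zeta]$. The
algebra $R\otimes\mQ$ is simple, because $E$ and $\mQ(\zeta)$ are linearly disjoint. The
$R$-stable abelian subvarieties of $\bar A_\mF$ correspond to its two-sided ideals, so
they are $0$ and $\bar A$. Hence, for a proper closed subgroup $\Gamma$, the group
$\bigcap_{r\in R}r^{-1}\Gamma$ is finite. Thus $V_m\not\subseteq\Gamma$ if $V_m\ne0$ and $m$
is large. As $V_m$ is not a union of fewer than $m$ proper subspaces, ($*$) holds.

Lemma \ref{33} gives a point $\hat x\in D^n$ of order prime to $p$, with conjugate
coordinates, such that $\sat(\rho\hat x)\cap\bar Z=\emptyset$. Its first coordinate $x\in D$
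has the same order as $\hat x$. If $ux\in Z$ with $u$ prime to this order, then
$u\hat x\in Z^n$ and $u\rho(\hat x)\in\bar Z$, a contradiction.

\smallskip
(c) $A\ne N$ and $d\ge2$. The points of $A/N$ over which the fibre of $Z$ has dimension at
least $d-1$ form a proper closed subset. By Lemma \ref{31}(3), it is avoided by $\sat(y)$
for some $y\ne0$ whose order is a power of a prime $m\ne p$. Lift $y$ to a point
$\tilde y\in A$ of $m$-power order. The set $(D-\tilde y)\cap N$ contains an irreducible
divisor $D'$ of $N$, and the finite union
\[
 Z'=\bigcup_{m\nmid u}(Z-u\tilde y)\cap N
\]
has codimension at least $2$ in $N$. By (b), there is $x'\in D'\cap N\{p'\}$ with
$\sat(x')\cap Z'=\emptyset$. Set $x=x'+\tilde y$. An integer $u$ prime to the order of $x$
is prime to $m$ and to the order of $x'$. So $ux\in Z$ would imply $ux'\in\sat(x')\cap Z'$.
\end{proof}

\section{Metabelian case}
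\label{s4}

Let $K\supseteq\mF$ be algebraically closed. As in \cite{ps,r2,ta}, we use the
Manin--Mumford theorem in characteristic $p$ \cite{hr}, \cite[\S\,3]{pr}. It says the
following. If $W$ is an irreducible subvariety of an abelian variety $A$ over $K$ and
$W\cap A\{p'\}$ is dense in $W$, then $W/\Stab W$ is a translate of the image of a constant
subvariety under a homomorphism from a constant abelian variety to $A/\Stab W$. The next
lemma collects consequences of the kind used in those papers.

\begin{lemma}\label{41}
Let $A$ be an abelian variety over $K$, and $\Delta$ an ample effective divisor on $A$.
\begin{enumerate}
\item Suppose that no component of $\Delta$ is abelian and that $\Delta\cap A\{p'\}$ is
dense in $\Delta$. Then there is an isogeny $f:A_0\otimes K\to A$, with $A_0$ over $\mF$,
such that $f^*\Delta$ is constant.
\item If such an isogeny exists and $p\nmid\chi(\Delta)$, then $A$ is constant.
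\item If $A$ is isogenous to a constant abelian variety and has $p$-rank at least
$\dim A-1$, then $A$ is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $W$ be a component of $\Delta$. The divisor $W/\Stab W$ is not abelian, so the
homomorphism in the Manin--Mumford theorem is surjective. Hence $A/\Stab W$ is isogenous to
a constant abelian variety. As $\Delta$ is ample, the intersection of these stabilizers is
finite. So there is an isogeny $f:A_0\otimes K\to A$. Torsion points are dense in each
component of $f^*\Delta$, and they are all defined over $\mF$. Thus $f^*\Delta$ is constant.

(2) The scheme-theoretic stabilizer $\Sigma$ of $\Delta$ lies in the kernel of the
polarization, which has order $\chi(\Delta)^2$. By faithful flatness, $f^{-1}\Sigma$ is the
stabilizer of $f^*\Delta$, so it is defined over $\mF$. Hence $A/\Sigma$ is constant. Now
$A$ is a quotient of $A/\Sigma$ by a group of order prime to $p$, so it is constant too.

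(3) The kernel of an isogeny $A_0\otimes K\to A$ is the product of an \'etale, a
multiplicative and a local-local part. The first two are defined over $\mF$. The third lies
in a constant formal group of dimension at most $1$, so it is the kernel of a power of the
Frobenius of that group.
\end{proof}

If the Jacobian of a curve over $K$ is constant, then so is its principal polarization, and
the curve is constant by the Torelli theorem.

For a curve $\kX$ over $\mF[[t]]$, let $\Th^c$ be the part of $\Th_K$, with multiplicities,
formed by the components in which the points of $J_{1,K}\{p'\}$ are dense.

\begin{theorem}\label{42}
Let $\kX$ be a new-constant curve over $\mF[[t]]$. Then $\Th^c$ is ample, and $J_K$ is
isogenous to a constant abelian variety. Moreover, $X_K$ is constant in each of the
following cases:
\begin{enumerate}
\item $p\le3$;
\item the $p$-rank of $X_s$ is at least $g-1$;
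\item $\Th_K$ has only one irreducible component.
\end{enumerate}
\end{theorem}
\begin{proof}
Take the closure of $\Th_K\cap J_{1,K}\{p'\}$ in $J_{1,K}$, and let $Z\subset J_{1,s}$ be
its specialization, formed over a finite extension of $\mF[[t]]$. The components of $Z$ of
codimension $1$ are those of the specialization $\Th^c_s$ of $\Th^c$.

Suppose that $\Th^c$ is not ample. Then the effective, possibly zero, divisor $\Th^c_s$ is
not ample. So it is invariant under a simple abelian subvariety $N$ \cite[\S\,6]{mu}. Since
$\Th_s$ is ample, it has a component $D$ that is not $N$-invariant. By Proposition
\ref{21}, $D$ is not abelian. Theorem \ref{34} gives $x\in D$ of order prime to $p$ with
$\sat(x)\cap Z=\emptyset$. Then $\sat(x)$ meets $\Th_s$ but not $\Th_K$, contrary to the
hypothesis.

Thus $\Th^c$ is ample. By Proposition \ref{21}, Lemma \ref{41}(1) applies to it. So
$J_{1,K}$ and $J_K$ are isogenous to a constant abelian variety, and case (2) follows from
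Lemma \ref{41}(3). In the other two cases it suffices, by Lemma \ref{41}(2), to show that
$p\nmid\chi(\Th^c)$. In case (3) we have $\Th^c=\Th_K$, so $\chi(\Th^c)=(p-1)^g$.

In case (1), consider the polynomial $P(z)=\chi(z\theta-\Th^c)$. Its square is the
characteristic polynomial of the endomorphism $\phi_\theta^{-1}\phi_{\Th^c}$, so $P$ is
monic with integer coefficients. Its roots are real \cite[\S\,16]{mu}. The class $\Th^c$ is
ample, and $(p-1)\theta-\Th^c$ is effective, hence nef. Therefore all roots lie in
$(0,p-1]\subseteq(0,2]$. For a root $r$, all conjugates of $r-1$ lie in $(-1,1]$ and their
product is an integer. This forces $r\in\{1,2\}$. So $\chi(\Th^c)=\pm P(0)$ is a product of
integers between $1$ and $p-1$.
\end{proof}

The proof shows that a negative answer to Tong's question would require $p\ge5$ and an
ample proper part $\Th^c$ of $\Th_K$ with $p\mid\chi(\Th^c)$. We do not know whether this
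can occur.

\begin{corol}\label{43}
Consider the curves $X$ over $\mF$ with a given group $\Pi_2(X)$.
\begin{enumerate}
\item Their Jacobians lie in finitely many isogeny classes.
\item If $p\le3$, or if their $p$-rank is at least $g-1$, there are only finitely many of
them up to isomorphism.
\end{enumerate}
\end{corol}
\begin{proof}
If (1) fails, apply Lemma \ref{13}(2) to infinitely many such curves with pairwise
non-isogenous Jacobians. By Proposition \ref{12} and Theorem \ref{42}, the geometric generic
Jacobian of the resulting family is isogenous to a constant one. Then the Jacobians of all
closed fibres are isogenous, a contradiction. If (2) fails, the same argument shows that a
family with two non-isomorphic closed fibres has a constant generic fibre, which is
impossible.
\end{proof}

\section{Three-step case}
\label{s5}

With one more step we can apply Theorem \ref{42} to all cyclic covers. The idea of
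recovering a deformation of the curve from generalized Prym varieties is Tamagawa's
\cite{ta}. Since a dense set of covers is now available, the infinitesimal Torelli argument
is short.

\begin{theorem}\label{51}
Let $\kX$ be a curve over $R=\mF[[t]]$. If specialization is bijective on $\Pi_3$, then
$X_K$ is constant.
\end{theorem}
\begin{proof}
Suppose that $X_K$ is not constant, and write $X=X_s$. The classifying map from the
universal deformation ring of $X$ to $R$ sends the maximal ideal onto a generating set of
some ideal $(t^n)$, $n\ge1$. So $\kX$ modulo $t^{n+1}$ is obtained from a first order
deformation $X_\xi$, with $0\ne\xi\in H^1(X,T_X)$, by the injection
$\mF[\eps]\to R/(t^{n+1})$, $\eps\mapsto t^n$. We regard $\xi$ as a linear form on
$H^0(\Om_X^2)$.

Let $x\ne0$ be a point of $J_{1,s}$ whose order is a power of a prime $m\ne p$, such that
$\sat(x)\cap\Th_s=\emptyset$. Let $\kY\to\kX$ be the corresponding cyclic cover. Let $\kQ$
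be the new part of its Jacobian, that is, the quotient by the image of the Jacobian of the
subcover of index $m$. This is an abelian scheme with ordinary fibres. By Proposition
\ref{12} and Theorem \ref{42}, $\kQ_K$ is isogenous to a constant abelian variety, so it is
constant by Lemma \ref{41}(3). By the N\'eron property, $\kQ$ becomes a trivial deformation
of $\kQ_s$ over a finite extension $R'$ of $R$. The maps $R\to R'$ and
$\mF[\eps]\to R/(t^{n+1})$ are injective. Looking at the universal deformation ring of
$\kQ_s$, we see that the new part $\kQ_\xi$ of the cover $Y_\xi\to X_\xi$ is a trivial
deformation as well.

Hence the Abel--Prym map $Y\to\kQ_s$ extends to a map $Y_\xi\to\kQ_s$. So every form $\om$
pulled back from $\kQ_s$ lifts to a section of the middle term of
\[
 0\to\kO_Y\to\Om_{Y_\xi/\mF}|_Y\to\Om_Y\to0 .
\]
This means that $\xi\cup\om=0$ in $H^1(Y,\kO_Y)$. Such forms include all elements of
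$H^0(X,\Om_X\otimes L)\subset H^0(Y,\Om_Y)$, where $L=F^*x$. The degree of the cover is
prime to $p$, so
\begin{equation}\label{e51}
 \xi(\om\om')=0\quad\text{for }\ \om\in H^0(\Om_X\otimes L),\
 \om'\in H^0(\Om_X\otimes L^{-1}).
\end{equation}
By Lemma \ref{31}(3), the line bundles $L$ obtained in this way are dense in $J_s$.
Condition \eqref{e51} is closed on $J_s\setminus\{0\}$, so it holds for all $L\ne\kO_X$.

A general quadratic differential has two different zeros $a$ and $b$. Write its divisor as
$D_1+D_2$, where $D_1\ge a$ and $D_2\ge b$ have degree $2g-2$. The divisors $D_1$ and
$D_1-a+b$ are not linearly equivalent, so one of them is not canonical. Therefore the
differential is a product $\om\om'$ as in \eqref{e51} with $L\ne\kO_X$. Thus $\xi=0$, a
contradiction.
\end{proof}

Together with Lemma \ref{13}(2), this gives the following result.

\begin{corol}\label{52}
For every prime $p$ there are, up to isomorphism, only finitely many curves $X$ over
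$\overline{\mF}_p$ with a given group $\Pi_3(X)$.
\end{corol}

\section{Families}
\label{s6}

If the special fibre may be chosen, the metabelian quotient suffices for all $p$. The
reduction to the field $\mF$ by spreading out follows \cite{st}.

\begin{theorem}\label{61}
Let $k$ be an algebraically closed field of characteristic $p$, and let $\kX\to S$ be a
non-isotrivial family of curves over a smooth connected $k$-variety $S$ of dimension $1$.
Then $\kX$ fails to be new-constant at some closed point of $S$. In particular,
specialization to that point is not bijective on $\Pi_2$.
\end{theorem}
\begin{proof}
Suppose that $\kX$ is new-constant at every closed point.

First let $k=\mF$. By Theorem \ref{42}, after replacing $S$ by an open subset of a finite
cover, there is an isogeny $f:A_0\times S\to J_1$. If the projection $f^{-1}\Th\to A_0$ were
not dominant, the generic fibre of $f^*\Th$ would be constant. As $\chi(\Th)=(p-1)^g$,
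Lemma \ref{41}(2) would then make the family isotrivial. So the image of this projection
contains the complement of a proper closed subset $Z_1\subset A_0$. The points $a$ with
$\{a\}\times S\subseteq f^{-1}\Th$ form another proper closed subset $Z_2$. By Lemma
\ref{31}(3), there is $y\in A_0\{p'\}$ such that $\sat(y)$ avoids $Z_1\cup Z_2$. The torsion
section $x=f(y)$ meets $\Th$ over some closed point, but no generator of $\gen x$ lies in
$\Th$ over the generic point. This is a contradiction.

Now let $k$ be arbitrary. For $n$ prime to $p$, let $\Sigma_n$ be the set of points $x$ of
the finite \'etale $S$-scheme $J_1[n]$ such that $\sat(x)$ meets $\Th$. Locally it is the
zero set of one function. Our assumption means that no $\Sigma_n$ has an isolated point.

Spread the family out to $\kS\to T$, where $T$ is a smooth irreducible $\mF$-variety with
$\mF(T)\subseteq k$. We may assume that $\kS\to T$ is smooth, with geometrically connected
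fibres of dimension $1$, and that the family is non-isotrivial on every fibre. Consider the
sets $\Sigma_n$ over $\kS$. Each of their components has codimension at most $1$ in the
smooth variety $J_1[n]$. A component of codimension $1$ does not dominate $T$, since it
would give an isolated point over $k$. So every component has fibres of positive dimension
over $T$, at each of its points. Hence no $\Sigma_n$ has an isolated point in the fibre over
a closed point of $T$. This contradicts the case $k=\mF$.
\end{proof}

\begin{corol}\label{62}
In a non-isotrivial family as above, the groups $\Pi_2$ of the closed fibres fall into
infinitely many isomorphism classes.
\end{corol}
\begin{proof}
Otherwise all but finitely many closed points of $S$ belong to infinite sets on which
$\Pi_2$ is constant. By Lemma \ref{13}(1), specialization is then bijective on $\Pi_2$ at all
points of a dense open subset. This contradicts Theorem \ref{61} for that subset.
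\end{proof}

One cannot replace $\Pi_2$ by $\Pi_1$ here, since $\Pi_1$ is the same for all ordinary
curves of genus $g$.

\section{Example}

We describe a family for which case (b) of Theorem \ref{34} is needed. Consider principally
polarized abelian threefolds over $\mF$ with Newton slopes $1/3$ and $2/3$. In this Newton
stratum the isogeny leaves have dimension $1$ \cite{oo}. Such threefolds are simple, so they
are Jacobians of smooth curves \cite{ou}. Thus, for every $p$, there is a non-isotrivial
family $\kX\to S$ of curves of genus $3$ whose Jacobians are all isogenous to one simple
threefold of $p$-rank $0$.

All fibres have the same abelianized fundamental group $\prod_{\ell\ne p}\mZ_\ell^6$. The
results of \cite{ps,r2,to} for large $p$-rank, for genus $2$ and for supersingular curves do
not apply. Our results give the following.
\begin{itemize}
\item For every $p$, infinitely many groups $\Pi_2(X_s)$ occur, and each group $\Pi_3(X_s)$
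occurs only finitely often.
\item If $p\le3$, then every closed fibre has a cyclic cover that is not new-ordinary,
although its deformation over the generic point is new-ordinary. So each group $\Pi_2(X_s)$
occurs only finitely often.
\item If $p\ge5$, the same holds provided that the theta divisor of the geometric generic
fibre is irreducible.
\end{itemize}

\end{document}
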